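# Exotic spheres as geodesic joins in nonnegative and positive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Durán and Püttmann showed that the Gromoll–Meyer sphere is the geodesic join of a closed geodesic and a minimal Brieskorn 5-sphere. They asked whether the geodesic behaviour of their metrics can be combined with nonnegative curvature. We show that each of their join metrics has a negatively curved plane. We then construct a nonnegatively curved metric with the same symmetry, for which every conclusion of their main theorem holds. We also show that every homotopy 7-sphere is the geodesic join of a closed geodesic and a minimal 5-sphere for an SO(3)-invariant metric of strictly positive sectional curvature. This last construction applies to exotic spheres in infinitely many dimensions.

## 1. Introduction

Let $N_0,N_1$ be disjoint closed submanifolds of a closed Riemannian manifold $M$, and let $\ell=\operatorname{dist}(N_0,N_1)$. Form the topological join $N_0*N_1$ using the interval $[0,\ell]$. We call $M$ the **geodesic join** of $N_0$ and $N_1$, of length $\ell$, if there is a homeomorphism $J:N_0*N_1\to M$ such that each curve $s\mapsto J(x,y,s)$ is a unit speed geodesic from $x$ to $y$.

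In this case $\operatorname{dist}(x,y)=\ell$ for all $x\in N_0$ and $y\in N_1$, and $J(x,y,\cdot)$ is the only minimizing segment from $x$ to $y$. Indeed, any such segment shares its midpoint with some $J(x',y',\cdot)$, and a shortest curve from $N_0$ to $N_1$ has no corner. In particular, $J$ is equivariant under all isometries preserving $N_0$ and $N_1$.

### Previous results

The Gromoll–Meyer sphere $\Sigma^7$ [GM] is a quotient of $\mathrm{Sp}(2)$. It carries a family of $\mathrm O(2)\times\mathrm{SO}(3)$-invariant metrics $\langle\,,\rangle_{\mu,\nu}$. The main theorem of Durán and Püttmann [DP, Theorem 1.1] provides a simple closed geodesic $\Sigma^1$ and a minimal sphere $\Sigma^5$ that is equivariantly diffeomorphic to the Brieskorn sphere $W^5_3$. For $\mu=1$, the sphere $\Sigma^7$ is their geodesic join, of length $\pi/2$.

In [DP, §7] they ask whether the behaviour of geodesics for $\mu=1$ can be combined with $\sec\ge0$. They exclude $\nu>4/11$ and leave small $\nu$ open. Durán, Püttmann and Rigas [DPR] later realized all 28 oriented homotopy 7-spheres as geodesic joins of a closed geodesic and a minimal 5-sphere, with no conclusion on the sign of the curvature.

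Curvature has been studied separately from joins. All homotopy 7-spheres admit $\sec\ge 0$ [GM, GZ, GKS]. Preprints of 2026 give $\sec>0$ on the following spaces:

- the Gromoll–Meyer sphere (Ouyang; Guo, Fang and Lu; see [P1, P2]);
- all homotopy 7-spheres (He, Liu and Yau [HLY]);
- all quotients of star bundles over linear spheres with a fixed point (Deng, Hu and Zhang [DHZ]; Galaz-García [GG1]).

The last class contains exotic spheres in infinitely many dimensions [GG2]. These results do not provide a geodesic join with a closed geodesic. To my knowledge, no exotic sphere was known to be such a join even with $\sec\ge0$.

### New results

The first result adds nonnegative curvature to the full statement of [DP, Theorem 1.1].

**Theorem A.** *The Gromoll–Meyer sphere has an $\mathrm O(2)\times\mathrm{SO}(3)$-invariant metric with $\sec\ge0$, and with $\sec>0$ near $\Sigma^1$, for which it is the geodesic join, of length $\pi/2$, of the simple closed geodesic $\Sigma^1$ and the minimal Brieskorn sphere $\Sigma^5\cong W^5_3$.*

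A new metric is needed here, because the case left open in [DP] has a negative answer.

**Proposition B.** *For every $\nu>0$, the metric $\langle\,,\rangle_{1,\nu}$ on $\Sigma^7$ has a plane of sectional curvature*
$$-\frac{3\nu^2}{(\nu+2)(\nu+4)}.$$

The second construction gives strictly positive curvature. Let $H=S^3$. A **star bundle** is a principal right $H$-bundle $\pi:P\to B$ with a commuting free left $H$-action $\star$; see [Sp]. The action $\star$ covers an action on $B$. The principal action descends to the manifold $M=P/\star$.

**Theorem C.** *Let $k\ge1$, and let $E$ be an orthogonal representation of $H$ of dimension $m+1\ge5$. Let $P$ be a star bundle over the unit sphere $S(\mathbb R^{k+1}\oplus E)$, where $H$ acts trivially on $\mathbb R^{k+1}$. Then $P/\star$ has an $H$-invariant metric with $\sec>0$ for which it is the geodesic join, of length $\pi/2$, of a totally geodesic round $k$-sphere and a minimal $m$-sphere. The minimal sphere is equivariantly diffeomorphic to $S(E)$.*

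**Corollary D.**

1. *Every homotopy 7-sphere has an $\mathrm{SO}(3)$-invariant metric with $\sec>0$ for which it is the geodesic join, of length $\pi/2$, of a simple closed geodesic and a minimal 5-sphere.*
2. *Let $n\ge11$, $n\equiv3\pmod4$ and $n\not\equiv255\pmod{256}$. There is an exotic $n$-sphere which, for each $k\in\{1,2,3\}$, has a metric with $\sec>0$ making it the geodesic join of a totally geodesic $S^k$ and a minimal $S^{n-k-1}$.*

*Proof.* By [DPR, Theorem 1], every homotopy 7-sphere is the quotient of a star bundle $P\subset S^7\times S^7$ over $S^7\subset\mathbb H^2$. The actions are $q\star(u,v)=(qu\bar q,qv)$ and $(u,v)h=(u,vh)$. Apply Theorem C with $k=1$ and $E=(\operatorname{Im}\mathbb H)^2$. The element $-1\in H$ acts trivially on the quotient.

By [GG2, Theorem A], for $b\ge2$ with $b\not\equiv63\pmod{64}$, some star bundle over $S(\mathbb R^4\oplus\mathbb H^b)$ has an exotic quotient. Here $H$ acts by left multiplication on $\mathbb H^b$. Take $E=\mathbb R^{3-k}\oplus\mathbb H^b$. ∎

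Only part 2 of this corollary uses a result from the 2026 preprints, and that result is topological. I do not obtain $\sec>0$ together with the full $\mathrm O(2)\times\mathrm{SO}(3)$ symmetry. I also do not claim that the new metrics have the additional wiedersehen property of [DP, Theorem 2.1].

## 2. Star bundles and joins

Give $\mathfrak h=\operatorname{Im}\mathbb H$ its Euclidean inner product. Let $P\to B$ be a star bundle over a closed manifold. Choose a $\star$-invariant connection $\omega$ with curvature $\Omega$, an invariant metric $g$ on $B$, and an invariant function $r>0$ on $B$. Both actions preserve
$$\hat g=\pi^*g+r^2|\omega|^2. \tag{1}$$
We give $M=P/\star$ the quotient metric.

For $\xi\in\mathfrak h$, let $Z_\xi$ be the corresponding vector field of the action $\star$. At each point of $P$ define linear maps $K:\mathfrak h\to TB$ and $T:\mathfrak h\to\mathfrak h$ by
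$$K\xi=d\pi(Z_\xi),\qquad T\xi=\omega(Z_\xi).$$

**Lemma 1.** *Let $N\subset B$ be a submanifold fixed pointwise by $H$. Each fibre over $N$ is a single $\star$-orbit. The set*
$$P_0=\{p\in\pi^{-1}(N): q\star p=pq\text{ for all }q\in H\}$$
*is an $\omega$-horizontal double cover of $N$. In particular, the restriction of $\omega$ to $\pi^{-1}(N)$ is flat, and $T$ is orthogonal there.*

*Proof.* Over $N$ we have $q\star p=p\rho(q)$, where $\rho$ is an injective endomorphism of $S^3$, hence an inner automorphism. So each fibre is one orbit and contains exactly two points of $P_0$.

The maps $p\mapsto q\star pq^{-1}$ preserve the horizontal distribution and cover the identity of $N$. Hence a horizontal lift of a curve in $N$ that starts in $P_0$ stays in $P_0$. Finally, $T=\mathrm{id}$ on $P_0$, and $T_{ph}=\operatorname{Ad}_{h^{-1}}T_p$. ∎

The next lemma is the lifting argument of [Du, DP, DPR], with a variable fibre radius.

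**Lemma 2.** *Suppose $(B,g)$ is the geodesic join, of length $\ell$, of a pointwise fixed submanifold $N_0$ and an invariant submanifold $N_1$. Then $M$ is the geodesic join, of length $\ell$, of the submanifolds $N_i'=\pi^{-1}(N_i)/\star$. Moreover $N_0'$ is isometric to $N_0$, and it is totally geodesic if $N_0$ is.*

*Proof.* Both projections from $P$ are Riemannian submersions, so $\operatorname{dist}(N_0',N_1')=\ell$. For $x\in N_0$ and $p\in\pi^{-1}(N_1)$, take the $\omega$-horizontal lift of $J(x,\pi(p),\cdot)$ ending at $p$. This defines a continuous map
$$N_0\times\pi^{-1}(N_1)\times[0,\ell]\to P.$$
It is equivariant for the action $\star$ on the middle factor. For parameters in $(0,\ell)$ it is a bijection onto the complement of $\pi^{-1}(N_0\cup N_1)$.

By Lemma 1 we can identify $N_0'$ with $N_0$, and the map descends to a continuous bijection $N_0'*N_1'\to M$. By compactness this is a homeomorphism. The resulting curves have speed at most one and join $N'_0$ to $N_1'$ in time $\ell$. So they are minimizing unit speed geodesics.

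Over $N_0$ the two submersions have the same fibres. Thus $N_0'$ is isometric to $N_0$. A geodesic of $B$ contained in $N_0$ lifts to a geodesic that is horizontal for both submersions, and so projects to a geodesic of $M$ contained in $N_0'$. ∎

## 3. A curvature criterion

Write $R(X,Y)=g(R(X,Y)Y,X)$ for the unnormalized sectional curvature. At a point of $P$, call a triple $(X,Y,V)\in TB\times TB\times\mathfrak h$ **admissible** if $|X|=|V|=1$, $Y\perp X$, and
$$g(X,K\xi)=0,\qquad g(Y,K\xi)+\langle V,T\xi\rangle=0\qquad\text{for all }\xi\in\mathfrak h. \tag{2}$$

**Lemma 3.** *Fix $g$, $\omega$, an invariant smooth function $\varphi$ on $B$, and a compact invariant set $\mathcal C\subset B$ on which $\sec_g>0$. Suppose that every admissible triple over $\mathcal C$ satisfies*
$$\mathcal Q:=R(X,Y)-\langle(\nabla_X\Omega)(X,Y),V\rangle-\operatorname{Hess}_g\varphi(X,X)>0. \tag{3}$$
*Let $g_\varepsilon$ be invariant metrics converging to $g$ in $C^2$, and put $r=\varepsilon+\varepsilon^3\varphi$. For small $\varepsilon>0$, the metric $\pi^*g_\varepsilon+r^2|\omega|^2$ induces $\sec>0$ on $\pi^{-1}(\mathcal C)/\star$.*

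The ideas of varying a small fibre radius at this order, and of testing only $\star$-horizontal planes, are used in [HLY]. Condition (3) is related to the criterion of [CDR].

*Proof.* Take an orthonormal coframe $e^i$ for $g_\varepsilon$, with connection forms $\bar\alpha^i_j$, and put $e^a=r\omega^a$. Let $c_{abc}$ be the permutation symbol, so that $d\omega^a=\Omega^a-c_{abc}\,\omega^b\wedge\omega^c$. The Levi-Civita forms of $P$ are
$$\alpha^i_j=\bar\alpha^i_j-\frac r2\Omega^a_{ij}e^a,\qquad
\alpha^a_i=\frac{r_i}{r}e^a+\frac r2\Omega^a_{ij}e^j,\qquad
\alpha^a_b=-\frac1r c_{abc}e^c.$$
Compute $\Theta=d\alpha+\alpha\wedge\alpha$, using the Bianchi identity and $|dr|=O(\varepsilon^3)$:
$$\Theta^a_i=\frac r4\nabla_i\Omega^a_{jl}\,e^j\wedge e^l
+\Big(\frac{r_{ij}}r\delta_{ab}+\frac12c_{abc}\Omega^c_{ij}-\frac{r^2}4\Omega^a_{lj}\Omega^b_{li}\Big)e^j\wedge e^b+O(\varepsilon^3),$$
$$\Theta^a_b=\frac{1-|dr|^2}{r^2}\,e^a\wedge e^b+O(1)\,e^i\wedge e^j+O(\varepsilon^3).$$
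The purely horizontal components of the curvature tensor are those of $g_\varepsilon$ up to $O(\varepsilon^2)$. The remaining components follow from the symmetries of the curvature tensor.

Consider a plane spanned by $X+U$ and $Y+V$. Here $X,Y$ are $\omega$-horizontal, and the vertical vectors $U,V$ are identified with elements of $\mathfrak h$ through $r\omega$. Put
$$a=|X\wedge Y|,\qquad b=|U\wedge V|,\qquad W^c=V^cX-U^cY.$$
We have the identity
$$W^{ic}W^{jd}-W^{id}W^{jc}=(X\wedge Y)^{ij}(U\wedge V)^{cd}.$$
It shows that the term of $\Theta^a_i$ containing the permutation symbol contributes $O(ab)$. It also shows that the term quadratic in $\Omega$ contributes a square, up to $O(\varepsilon^2ab)$. Hence the unnormalized curvature of the plane is
$$\begin{aligned}
\mathcal K={}&R(X,Y)+\varepsilon^{-2}b^2-\varepsilon\sum_c(\nabla_{W^c}\Omega)^c(X,Y)-\varepsilon^2\sum_c\operatorname{Hess}\varphi(W^c,W^c)\\
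&+\frac{\varepsilon^2}4\Big|\sum_c\Omega^c(W^c,\cdot)\Big|^2+o\big(a^2+\varepsilon^2|W|^2+\varepsilon^{-2}b^2\big),
\end{aligned}\tag{4}$$
uniformly as $\varepsilon\to0$.

By O'Neill's formula it suffices to prove $\mathcal K>0$ on planes orthogonal to the $\star$-orbits. Suppose that, along a sequence $\varepsilon\to0$, there are such planes over $\mathcal C$ with $\mathcal K\le0$.

Choose orthonormal bases of these planes with $X\perp Y$ and $|X|\ge|Y|$. Then $U\perp V$, $|U|\le|V|$ and $|W|\le1$. Since $\sec_g>0$ on $\mathcal C$, formula (4) gives
$$|X||Y|=O(\varepsilon),\qquad |U||V|=O(\varepsilon^2).$$
It follows that $|X|\to1$, $|V|\to1$, $Y=O(\varepsilon)$ and $U=O(\varepsilon^2)$.

Pass to a subsequence along which the base points and the triples $(X,Y/\varepsilon,V)$ converge. Orthogonality to $Z_\xi$ reads
$$g_\varepsilon(X,K\xi)+r\langle U,T\xi\rangle=0,\qquad g_\varepsilon(Y,K\xi)+r\langle V,T\xi\rangle=0.$$
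So the limit triple is admissible. By (4), $\liminf\varepsilon^{-2}\mathcal K\ge\mathcal Q>0$, a contradiction. ∎

## 4. The Gromoll–Meyer sphere

Let $P=\mathrm{Sp}(2)$, with
$$Ah=A\operatorname{diag}(1,h),\qquad q\star A=qA\operatorname{diag}(\bar q,1).$$
The projection to $B=S^7\subset\mathbb H^2$ takes the first column $u$, and $\Sigma^7=P/\star$. The group $\mathrm O(2)$ acts by left multiplication, and the principal action induces the action of $\mathrm{SO}(3)$. The submanifolds $\Sigma^1$ and $\Sigma^5$ correspond, as in Lemma 2, to $S^1=S(\mathbb R^2)$ and $S^5=S((\operatorname{Im}\mathbb H)^2)$.

The left invariant metric $\langle\,,\rangle_{\mu,\nu}$ on $\mathrm{Sp}(2)$ is given by
$$\left|\begin{pmatrix}x&-\bar y\\y&z\end{pmatrix}\right|^2=\mu|x|^2+|y|^2+\nu|z|^2.$$
Let $\omega$ be the lower right entry of $A^{-1}dA$. Then
$$\langle\,,\rangle_{\mu,\nu}=\pi^*g_\mu+\nu|\omega|^2,\qquad g_\mu=|du|^2-(1-\mu)|\bar u^{t}du|^2. \tag{5}$$
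In particular $g_1$ is the round metric.

### 4.1. The curvature of Sp(2)

Let $Q=\langle\,,\rangle_{1/2,1/2}$, which is biinvariant. Write $X=X_0+X_1+X_2$ for the off-diagonal, upper diagonal and lower diagonal parts of $X\in\mathfrak{sp}(2)$. Put $\lambda_1=2\mu$, $\lambda_2=2\nu$, $a_i=[X_0,Y_0]_i$ and $b_i=[X_i,Y_i]$ for $i=1,2$. The unnormalized curvature is
$$\frac14\Big|\sum_i\lambda_i([X_0,Y_i]+[X_i,Y_0])\Big|_Q^2
+\sum_i\Big(\frac{\lambda_i}4|b_i+(3-2\lambda_i)a_i|_Q^2+(1-\lambda_i)^3|a_i|_Q^2\Big). \tag{6}$$

To verify this, write the metric as $Q(\Phi\,\cdot,\cdot)$ and put $\beta(X,Y)=\frac12([X,\Phi Y]+[Y,\Phi X])$. The standard formula [Be, 7.30] expresses the curvature as
$$\begin{aligned}&\tfrac12Q([\Phi X,Y]+[X,\Phi Y],[X,Y])-\tfrac34Q(\Phi[X,Y],[X,Y])\\&\qquad+Q(\beta(X,Y),\Phi^{-1}\beta(X,Y))-Q(\beta(X,X),\Phi^{-1}\beta(Y,Y)).\end{aligned}$$
Put $X'=(\Phi-1)X$ and $Y'=(\Phi-1)Y$. Then $\beta(X,Y)=\frac12([X_0,Y']-[X',Y_0])$, which is off-diagonal. By the Jacobi identity the second line equals
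$$\tfrac14\big|[X_0,Y']+[X',Y_0]\big|_Q^2-\sum_i(\lambda_i-1)^2Q(a_i,b_i).$$
The off-diagonal terms now add up to the first term of (6). The $i$th diagonal terms add up to
$$(1-\tfrac34\lambda_i)|a_i|_Q^2+\lambda_i(\tfrac32-\lambda_i)Q(a_i,b_i)+\tfrac14\lambda_i|b_i|_Q^2.$$
Completing the square gives (6).

Since $|\operatorname{Im}(\bar xy)|=|\operatorname{Im}(x\bar y)|$ for quaternions $x,y$, we have $|a_1|_Q=|a_2|_Q$. Thus (6) gives
$$\mu+\nu\le1\quad\Longrightarrow\quad \sec\ge0\ \text{ on }(\mathrm{Sp}(2),\langle\,,\rangle_{\mu,\nu}). \tag{7}$$
This implication is due to Qian, Tang and Yan [QTY].

### 4.2. Proof of Proposition B

Let $\mu=1$ and $A=\operatorname{diag}(j,1)$. After left translation to the identity, the $\star$-orbit through $A$ has the orthogonal basis
$$Z_i=\operatorname{diag}(-2i,i),\qquad Z_j=\operatorname{diag}(0,j),\qquad Z_k=\operatorname{diag}(-2k,k).$$
The vectors
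$$X=\begin{pmatrix}j&-1\\1&0\end{pmatrix},\qquad Y=\begin{pmatrix}k&-i\\-i&2k/\nu\end{pmatrix}$$
are orthogonal to this basis and to each other. Also $|X|^2=2$ and $|Y|^2=2+4/\nu$.

For this pair the first term of (6) vanishes. The diagonal entries of $a_1,b_1,a_2,b_2$ are $2i,2i,-2i,0$, so $|a_i|_Q^2=2$. Hence (6) equals $-2+(2-3\nu)=-3\nu$.

To compute the O'Neill term, put $\vartheta_\xi=\langle Z_\xi,\cdot\rangle$ and $\xi'=A^{-1}\xi A$. Using left invariant extensions of $X$ and $Y$,
$$d\vartheta_\xi(X,Y)=-\langle[X,\xi'],Y\rangle+\langle[Y,\xi'],X\rangle-\langle Z_\xi,[X,Y]\rangle.$$
The diagonal of $[X,Y]$ is $(4i,-2i)$. For $\xi=j,k$ all three terms vanish. For $\xi=i$ they are $-4$, $-4$ and $8+2\nu$, with sum $2\nu$. Since $|Z_i|^2=4+\nu$, the unnormalized curvature in $\Sigma^7$ is
$$-3\nu+\frac34\,\frac{4\nu^2}{4+\nu}=-\frac{12\nu}{4+\nu}.$$
Dividing by $|X|^2|Y|^2$ gives the result. ∎

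### 4.3. Proof of Theorem A

We start from a metric with $\mu+\nu=1$ and $\mu$ close to $1$. We then restore the join by changing the metric only near $\Sigma^1$.

**A neighbourhood where Lemma 3 applies.** Let $t$ be the round distance from $S^1$, so that $S^5=\{t=\pi/2\}$. Take $g=g_1$, $\varphi=0$ and $\mathcal C=\{t\le4\tau\}$. For small $\tau>0$, Lemma 1 and continuity give $\|T^{-1}\|\le2$ over $\mathcal C$. Also $\|K\|\le2\sin t\le8\tau$ there.

Applying (2) with $\xi=T^{-1}V$ shows that every admissible triple has $|Y|\ge1/(16\tau)$. On the other hand, $\mathcal Q\ge|Y|^2-C|Y|$ with $C$ independent of $\tau$. Fix $\tau<\pi/10$ so small that (3) holds over $\mathcal C$.

**Restoring the join on $S^7$.** For $\mu$ close to $1$, the $g_\mu$-normal exponential map of $S^5$ maps the open disc bundle of radius $\pi/2-\tau/2$ diffeomorphically onto a neighbourhood of $\{t\ge\tau\}$. Let $t_\mu$ be $\pi/2$ minus the radial coordinate of this map. Then $|dt_\mu|_{g_\mu}=1$ off $S^5$, and $t_\mu\to t$ smoothly on $\{\tau\le t\le4\tau\}$ as $\mu\to1$.

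Choose a cutoff $\chi=\chi(t)\in[0,1]$ equal to $1$ for $t\le2\tau$ and to $0$ for $t\ge3\tau$. Define
$$\tilde t=\chi t+(1-\chi)t_\mu,\qquad g'=\chi g_1+(1-\chi)g_\mu,\qquad \tilde g_\mu=|d\tilde t|^2_{g'}\,g'.$$
The conformal factor is $1$ outside $\{2\tau\le t\le3\tau\}$; we extend it by $1$ over $S^1\cup S^5$. For $\mu$ close to $1$, $\tilde g_\mu$ is a smooth $\mathrm O(2)\times H$-invariant metric. It is round near $S^1$, equals $g_\mu$ for $t\ge3\tau$, and converges smoothly to $g_1$.

By construction $|d\tilde t|_{\tilde g_\mu}=1$ off $S^1\cup S^5$. So $S^1$ and $S^5$ have distance $\pi/2$. The gradient lines of $\tilde t$ are minimizing geodesics from $S^1$ to $S^5$, and they foliate the complement of these two spheres.

These lines start as the round geodesics $\cos s\cdot x+\sin s\cdot p$, with $(x,p)\in S^1\times S^5$. They end at the points
$$e_\mu(x,p)=\exp_x^{\tilde g_\mu}(\tfrac\pi2p)\in S^5.$$
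As $\mu\to1$, the map $e_\mu$ converges in $C^1$ to $(x,p)\mapsto p$. Hence $(x,p)\mapsto(x,e_\mu(x,p))$ is a diffeomorphism of $S^1\times S^5$ for $\mu$ close to $1$. It follows that $(S^7,\tilde g_\mu)$ is the geodesic join of $S^1$ and $S^5$.

**The metric.** For small $\varepsilon$, give $\mathrm{Sp}(2)$ the metric
$$\pi^*\tilde g_{1-\varepsilon^2}+\varepsilon^2|\omega|^2.$$
The quotient metric on $\Sigma^7$ is $\mathrm O(2)\times\mathrm{SO}(3)$-invariant. Over $\{t\le4\tau\}$ it has $\sec>0$ by Lemma 3. Over $\{t>3\tau\}$ it is induced by $\langle\,,\rangle_{1-\varepsilon^2,\varepsilon^2}$, so it has $\sec\ge0$ by (7) and O'Neill's formula. By Lemma 2, $\Sigma^1$ is a simple closed geodesic, and $\Sigma^7$ is the geodesic join of $\Sigma^1$ and $\Sigma^5$, of length $\pi/2$.

**Minimality.** As in [DP, DPR], this follows from symmetry. The sphere $\Sigma^5$ is the regular zero set of $\operatorname{Re}u:\Sigma^7\to\mathbb R^2$. Given $[A]\in\Sigma^5$, choose a unit imaginary quaternion $q$ orthogonal to both entries of $u$. Then $q\star(-A)$ has first column $u$, so it equals $Ah$ for some $h\in H$.

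The isometry $[A']\mapsto[-A'h^{-1}]$ fixes $[A]$ and changes the sign of $\operatorname{Re}u$. It therefore acts as $-1$ on the normal space of $\Sigma^5$ at $[A]$, so the mean curvature vector vanishes there. Finally, the equivariant diffeomorphism $\Sigma^5\cong W^5_3$ of [DP, Theorem 1.1] remains valid, since we have changed neither the submanifold nor the action. ∎

## 5. Proof of Theorem C

Let $S=S(E)$, with unit round metric $\gamma$. Choose $\kappa>0$ such that the action fields on $S$ satisfy $|K\xi|_\gamma\le\kappa|\xi|$.

Let $D$ be a closed ball of radius $\ell=\pi/8$ and centre $o$ in the unit $(k+1)$-sphere. Let $z$ be the distance from $\partial D$. The metric of $D$ is
$$g_D=dz^2+b(z)^2d\theta^2,\qquad b(z)=\sin(\ell-z),$$
where $d\theta^2$ is the unit metric of $S^k$. The map $(z,\theta,p)\mapsto(\cos4z\cdot\theta,\ \sin4z\cdot p)$ identifies $B=S(\mathbb R^{k+1}\oplus E)$ with $D\times S$, with the factor $S$ collapsed over $\partial D$.

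We use a metric $g=g_D+f^2\gamma$, where $f$ and $\varphi$ are functions on $D$. Write $X=X_D+X_S$, and let $X_S^j$ be the components of $X_S$ in a $\gamma$-orthonormal frame. Put $W_j=Y_S^jX_D-X_S^jY_D$. The warped product formulas are
$$R(X,Y)=R_D(X_D,Y_D)+f^2(1-|df|^2)|X_S\wedge Y_S|_\gamma^2-f\sum_j\operatorname{Hess}_Df(W_j,W_j), \tag{8}$$
$$\operatorname{Hess}_g\varphi(X,X)=\operatorname{Hess}_D\varphi(X_D,X_D)+f\langle df,d\varphi\rangle|X_S|_\gamma^2. \tag{9}$$

The plan is to make $f$ and $\varphi$ concave, with $\langle df,d\varphi\rangle$ very negative in one region and $f^3\langle df,d\varphi\rangle$ at most slightly positive elsewhere. We put all the curvature of the connection in that region. We then smooth the data at $\partial D$, and finally make the sphere over $o$ minimal.

There are four parameters, chosen in the order $\Lambda,\delta,w,\varepsilon$. The first is large and the others are small. In Steps 1–4, the constants $c,C>0$ are independent of $\Lambda$ and of small $\delta$.

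### Step 1. Two concave functions

Choose a point $e$ of the unit $(k+1)$-sphere at distance $\pi/4$ from $o$. Put $\psi=10\cos\operatorname{dist}(\cdot,e)$. On $D$ we have $\operatorname{Hess}\psi=-\psi g_D<0$. At the boundary point nearest to $e$, we have $\partial_z\psi=-10\sin(\pi/8)<-2$. Choose $z_0>0$ and closed balls $I_0\subset\operatorname{int}I\subset S^k$ such that
$$\partial_z\psi\le-2\quad\text{on }[0,z_0]\times I.$$

Next choose a smooth function $u_0\ge0$ on $D$ with
$$\operatorname{Hess}u_0<0,\qquad du_0(o)=0,\qquad u_0(0,\theta)=\begin{cases}1,&\theta\in I_0,\\0,&\theta\notin I.\end{cases}$$
To obtain it, take a nonnegative function with such boundary values that vanishes near $o$, and add a large multiple of $\cos(\ell-z)-\cos\ell$.

Fix a smooth function $F$ on $[0,\infty)$ with $F(s)=s$ on $[0,1]$, $F''<0$ on $(1,4)$, and $F$ constant on $[4,\infty)$. The function $L(s)=F(s)-sF'(s)=-\int_0^s\sigma F''(\sigma)\,d\sigma$ satisfies
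$$1-F'\le L\le4(1-F'). \tag{10}$$
Define
$$u=u_0+\delta^3,\qquad s=\frac{\sin z}{\delta u},\qquad f=\delta uF(s),\qquad \Psi=\psi+f,\qquad\varphi=\Lambda\delta^{-3}\Psi.$$
For small $\delta$ we have $f=F(4)\delta u$ near $o$. So $f$ is smooth and $df(o)=0$. Moreover,
$$f\le\sin z,\qquad f\le C\delta,\qquad f=\sin z\ \text{ where }\sin z\le\delta^4. \tag{11}$$

Differentiating, with $F',F'',L$ evaluated at $s$, gives
$$df=F'\cos z\,dz+\delta L\,du, \tag{12}$$
$$\operatorname{Hess}f=F'\operatorname{Hess}(\sin z)+\delta L\operatorname{Hess}u+\delta uF''\,ds^2. \tag{13}$$
Here $\operatorname{Hess}(\sin z)=-\sin z\,dz^2+bb'\cos z\,d\theta^2$ and $b'<0$. Since $F'+L\ge1$, both $f$ and $\varphi$ have negative definite Hessian on $D\cap\{z>0\}$.

For small $\delta$, (10) and (12) give $|df|\le F'\cos z+\frac12(1-F')$. By convexity of the square,
$$1-|df|^2\ge F'\sin^2z+\tfrac34(1-F'). \tag{14}$$
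So (8) shows that $\sec_g>0$ for $z>0$. Since $|df|\le 1$, we also have
$$|d\Psi|\le C,\qquad \partial_z\Psi\le-1\ \text{ on }[0,z_0]\times I. \tag{15}$$

The key estimate is
$$f^3\langle df,d\varphi\rangle\le C\Lambda\delta\,(1-|df|^2). \tag{16}$$
To prove it, use (12) to write the left side as
$$\Lambda\delta^{-3}f^3F'\cos z\,\partial_z\Psi+\Lambda\delta^{-2}f^3L\langle du,d\Psi\rangle.$$
By (10) and (11), the second summand is at most $C\Lambda\delta(1-F')$.

The first summand vanishes unless $s<4$. In that case $\sin z<4\delta(u(0,\theta)+Cz)$, and hence $z\le C\delta\,u(0,\theta)$.

- If $\theta\in I$, then $z\le z_0$, and the first summand is nonpositive by (15).
- If $\theta\notin I$, then $z\le C\delta^4$, and the first summand is at most $C\Lambda\delta F'\sin^2z$ by (11).

Together with (14), this proves (16).

### Step 2. Localizing the connection

Put
$$\Delta_\delta=\{2\delta\le z\le3\delta,\ \theta\in I_0\}\subset D,\qquad \mathcal T=\Delta_\delta\times S.$$
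Let $D_+\subset\mathbb R^{k+1}\times[0,\infty)$ be the closed unit hemisphere. Fix a small $\delta_0$.

There is a smooth map $\sigma=(\sigma_1,\sigma_2):D\to D_+$ that equals $(\theta,0)$ near $\partial D$ and has $\sigma_2$ supported in the interior of $\Delta_{\delta_0}$. To construct it, choose an interior point $x_*$ of $\Delta_{\delta_0}$ and a smooth map $\rho:D\setminus\{x_*\}\to S^k$ equal to $\theta$ near $\partial D$. Set $\sigma=(\cos\eta\cdot\rho,\ \sin\eta)$, where $\eta:D\to[0,\pi/2]$ is supported in the interior of $\Delta_{\delta_0}$ and equals $\pi/2$ near $x_*$.

For $\delta<\delta_0$, precompose $\sigma$ with a diffeomorphism of $D$ that changes only $z$. Choose it to be the identity near $z=0$ and $z=\ell$, and to be $z\mapsto\delta_0z/\delta$ on $[2\delta,3\delta]$. We still call the composite $\sigma$. It defines a smooth equivariant map
$$\Xi:B\to B,\qquad \Xi(x,p)=(\sigma_1(x),\ \sigma_2(x)p).$$

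The identity of $B$ arises in the same way from the map $(\cos4z\cdot\theta,\sin4z)$. This map has the same boundary values as $\sigma$, and $D_+$ is a disc. So $\Xi$ is equivariantly homotopic to the identity. The homotopy can be taken smooth [Br, VI.4.2]. Parallel transport along it, for an invariant connection, gives an isomorphism of star bundles $\Xi^*P\cong P$.

Fix an invariant connection $\omega_0$ on $P$. From now on we use the bundle $\Xi^*P$ and the connection $\omega=\Xi^*\omega_0$. They have three properties.

**(a)** Over $\mathcal T$, in the coordinates $(\zeta,\theta,p)$ with $\zeta=z/\delta$, the bundle and connection are independent of $\delta$.

**(b)** Outside $\mathcal T$, we have $\Omega=0$ and $T$ is orthogonal.

**(c)** For a small disc $D'$ around $o$, the bundle over $D'\times S$ is $D'\times S\times H$, with $\omega=h^{-1}dh$ and $q\star(x,p,h)=(x,qp,qh)$.

Property (a) holds by construction. Property (b) follows from Lemma 1, because $\Xi$ maps the complement of $\mathcal T$ into the fixed sphere $S^k$. For (c), lift $\sigma_1|_{D'}$ to the double cover $P_0$ of Lemma 1, and use the lift as a section.

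### Step 3. Condition (3) over $\mathcal T$

Use the reference metric $g_0=d\zeta^2+d\theta^2+\gamma$ on $[2,3]\times I_0\times S$. In this step, norms of vectors and their products refer to $g_0$. Write $X_\theta$ for the component of $X$ tangent to $S^k$, and put
$$N^2=|X_\theta\wedge Y_\theta|^2+|X_\theta\otimes Y_S-Y_\theta\otimes X_S|^2.$$

As $\delta\to0$, we have $u\to1$, $s\to\zeta$ and $f/\delta\to F(\zeta)$ smoothly in these coordinates. Hence $F'$, $1-F'$, $-F''$ and $f/\delta$ are bounded below by a positive constant. Equations (12)–(15) give
$$-\operatorname{Hess}_Df\ge c(d\theta^2+\delta\,d\zeta^2),\qquad 1-|df|_{g_D}^2\ge c,\qquad \langle df,d\Psi\rangle_{g_D}\le-c. \tag{17}$$
For the first inequality, (13) gives the lower bound $c(d\theta^2+\delta\,ds^2)$, and $ds\to d\zeta$.

Substituting (17) into (8) and (9), and using $\operatorname{Hess}\psi<0$, we obtain
$$R(X,Y)\ge c\big(\delta^2|X\wedge Y|^2+\delta N^2\big), \tag{18}$$
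$$-\operatorname{Hess}_g\varphi(X,X)\ge c\Lambda\big(\delta^{-2}|X|^2+\delta^{-3}|X_\theta|^2\big). \tag{19}$$

We next estimate $\nabla\Omega$. In the present coordinates,
$$g=b(\delta\zeta)^2d\theta^2+\delta^2\big(d\zeta^2+(f/\delta)^2\gamma\big).$$
The Koszul formula gives
$$\nabla^g_XY-\nabla^{g_0}_XY=-\delta^{-1}bb'\,\langle X_\theta,Y_\theta\rangle\,\partial_\zeta+\Gamma(X,Y),$$
where the tensor $\Gamma$ is bounded independently of $\delta$.

By (a), $\Omega$ is a fixed form. So, up to an error of size $C|X||X\wedge Y|$, the value $(\nabla_X\Omega)(X,Y)$ equals
$$\delta^{-1}bb'\;\Omega\big(\partial_\zeta,\ |X_\theta|^2Y-\langle X_\theta,Y_\theta\rangle X\big).$$
The $\zeta$-component of the second argument contributes nothing, because $\Omega$ is alternating. The remaining components have norm at most $|X_\theta|N$. Therefore
$$|(\nabla_X\Omega)(X,Y)|\le C\big(|X||X\wedge Y|+\delta^{-1}|X_\theta|N\big).$$
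Combining this with (18) and completing squares gives
$$R(X,Y)-|(\nabla_X\Omega)(X,Y)|\ge-C\big(\delta^{-2}|X|^2+\delta^{-3}|X_\theta|^2\big). \tag{20}$$

Fix $\Lambda$ so large that $c\Lambda$ in (19) exceeds $C$ in (20). Then (3) holds over $\mathcal T$ for all small $\delta$.

### Step 4. Condition (3) outside $\mathcal T$, for $z>0$

Fix $\delta$ small enough for the preceding steps, and so that (16) gives
$$\kappa^2f^3\langle df,d\varphi\rangle<1-|df|^2\qquad(z>0). \tag{21}$$

Let $(X,Y,V)$ be admissible. By (b) there is a unit vector $\xi$ with $T\xi=V$. Then (2) gives
$$g(X,K\xi)=0,\qquad g(Y,K\xi)=-1. \tag{22}$$
Choose the first vector of the $\gamma$-orthonormal frame in the direction of $K\xi$. Then $X_S^1=0$ and $|Y_S^1|\ge1/(\kappa f^2)$. Thus $|X_S\wedge Y_S|_\gamma\ge|X_S|_\gamma/(\kappa f^2)$.

All three terms of (8) are nonnegative. Keeping only the second and using (9), we get
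$$\mathcal Q\ge-\operatorname{Hess}_D\varphi(X_D,X_D)+\frac{1-|df|^2-\kappa^2f^3\langle df,d\varphi\rangle}{\kappa^2f^2}\,|X_S|_\gamma^2.$$
This is positive by (21) and the strict concavity of $\varphi$.

### Step 5. Smoothing at $z=0$

The metric $g$ and the function $\varphi$ are not yet smooth on $B$ along $z=0$. We change them on $\{z\le w\}$, where $w<\delta^4$ is small. This region is disjoint from $\mathcal T$, and $f=\sin z$ on it by (11).

Replace $b$ by a smooth function $b_w$ with these properties:

- $b_w=b$ near $w$ and beyond;
- $b_w''\le-\frac14$ on $[0,w]$;
- $b_w'(0)=0$, and $b_w''$ is constant near $0$.

Such a function is obtained by prescribing $b_w''$ with $\int_0^wb_w''=b'(w)$. This is possible for small $w$, because $b''<-\frac14$ near $0$ and $b'(w)\to-\cos(\pi/8)$.

The function $b_w$ is positive on $[0,w]$ and even near $0$. Hence
$$g=dz^2+b_w^2\,d\theta^2+\sin^2z\,\gamma$$
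is smooth along $z=0$, and the round sphere $S^k=\{z=0\}$ is totally geodesic.

On $0<z\le w$ the curvature operator of $g$ is diagonal, with eigenvalues among
$$-\frac{b_w''}{b_w},\qquad \frac{1-b_w'^2}{b_w^2},\qquad-\frac{b_w'\cot z}{b_w},\qquad1.$$
We have $z/4\le-b_w'\le-b'(w)$ and $b(w)\le b_w\le b(w)+w<1$. So all these eigenvalues are at least $1/5$ for small $w$. By continuity, $\sec_g\ge 1/5$ at $z=0$ as well.

Fix a smooth function $\chi:[0,1]\to[0,1]$ that vanishes near $0$ and equals the identity near $1$. On $\{z\le w\}$ replace $\varphi(z,\theta)$ by $\varphi(w\chi(z/w),\theta)$. The new function is smooth on $B$. Its first derivatives in $(z,\theta)$ are bounded independently of $w$, and its second derivatives are $O(1/w)$.

Its $z$-derivative vanishes for $z\le cw$, so the term $\cot z\,\partial_z\varphi$ of the Hessian is also $O(1/w)$. Since $b_w'/b_w$ is bounded, we conclude that
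$$\operatorname{Hess}_g\varphi\le (C'/w)\,g\quad\text{on }\{z\le w\},$$
with $C'$ independent of $w$.

By (22), there are no admissible triples at $z=0$, where $K=0$. For $0<z\le w$, every admissible triple has $|Y|_g\ge1/(\kappa w)$. Hence
$$\mathcal Q\ge\frac1{5\kappa^2w^2}-\frac{C'}w.$$
Fix $w$ so small that this is positive. The data $g,\omega,\varphi$ now satisfy the hypotheses of Lemma 3 on all of $B$.

### Step 6. Making the central sphere minimal

Put $r=\varepsilon+\varepsilon^3\varphi$. Over $D'\times S$ we replace $g$ by
$$g_\varepsilon=g_D+a^2\gamma,\qquad a=fe^{\lambda_\varepsilon},$$
where $\lambda_\varepsilon(x,p)$ is an invariant function supported near $\{o\}\times S$. Elsewhere we set $g_\varepsilon=g$.

By (c), the map $(x,p,h)\mapsto(x,h^{-1}p)$ identifies the corresponding part of $M$ equivariantly with $D'\times S$. The quotient metric there is $g_D+\check g_x$, where $\check g_x$ is the quotient of $a^2\gamma+r^2g_H$ on $S\times H$.

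Let $K_p:\mathfrak h\to T_pS$ be the action map, with adjoint $K_p^*$ taken with respect to $\gamma$. Dividing the volume density of $S\times H$ by that of the orbits gives
$$d\mathrm{vol}_{\check g_x}=\frac{a^mr^3}{\sqrt{\det(a^2K_p^*K_p+r^2)}}\;d\mathrm{vol}_\gamma. \tag{23}$$

We will have $\lambda_\varepsilon(o,\cdot)=0$. Put
$$A_p=\frac{f(o)}{r(o)}K_p,\qquad n(p)=3-\operatorname{tr}(1+A_p^*A_p)^{-1}\in[0,3).$$
The function $n$ is $H$-invariant. Since $df(o)=0$, the logarithmic derivative of (23) with respect to $x$, at $x=o$, is
$$(m-n)\,d_o\lambda_\varepsilon+n\,d_o\log r. \tag{24}$$

Use normal coordinates $x$ at $o$, and let $\chi_0$ be a compactly supported cutoff equal to $1$ near the origin. Define
$$\lambda_\varepsilon(x,p)=-\chi_0(x/\varepsilon)\,(d_o\log r)(x)\,\frac{n(p)}{m-n(p)}.$$
The denominator is at least $1$ because $m\ge4$. With this choice (24) vanishes for all $p$. By the first variation formula, $\{o\}\times S$ is minimal in $M$.

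It remains to check that $g_\varepsilon\to g$ in $C^2$. For every linear map $A$, the operators
$$(1+A^*A)^{-1},\qquad A(1+A^*A)^{-1},\qquad A(1+A^*A)^{-1}A^*$$
have norm at most $1$. Differentiating the inverse twice therefore shows that $A\mapsto\operatorname{tr}(1+A^*A)^{-1}$ has uniformly bounded first and second derivatives.

As a map $\mathfrak h\to E$, $A_p$ is linear in $p$ with coefficients of size $O(1/\varepsilon)$. Thus $n/(m-n)$ has $C^j$-norm $O(\varepsilon^{-j})$ for $j\le2$. Since $d_o\log r=O(\varepsilon^2)$, the factor $\chi_0(x/\varepsilon)(d_o\log r)(x)$ has $C^j$-norm $O(\varepsilon^{3-j})$. Hence $\|\lambda_\varepsilon\|_{C^2}=O(\varepsilon)$, as required.

### Conclusion

For small $\varepsilon$, Lemma 3 shows that $\pi^*g_\varepsilon+r^2|\omega|^2$ induces an $H$-invariant metric with $\sec>0$ on $M$.

For $0<z<\ell$, the metric $g_\varepsilon$ is the sum of $dz^2$ and a metric on the level sets $S^k\times S$. So the $z$-lines are minimizing geodesics, and they exhibit $(B,g_\varepsilon)$ as the geodesic join of $S^k$ and $\{o\}\times S$. Lemma 2 transfers this join to $M$. The first factor is round and totally geodesic by Step 5. The second is minimal and equivariantly diffeomorphic to $S(E)$ by Step 6. A constant rescaling makes the length $\pi/2$. ∎
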